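\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\step}[1]{\par\medskip\noindent\underline{Step #1.}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{coro}[theorem]{Corollary}

\title[Roundness of the near-critical asymptotic shape]{Roundness of the
asymptotic shape for the chemical distance and first-passage percolation
near the critical point of the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the asymptotic shape for the chemical distance in
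supercritical bond percolation on $\Z^2$, suitably rescaled, converges to a
Euclidean disk as $p$ decreases to $1/2$. This was conjectured by Benjamini.
The same holds for first-passage percolation on the infinite cluster with
any stationary, finitely dependent passage times bounded away from zero and
infinity, even if they have no rotation or reflection symmetry. The proof is
discrete and does not use conformal invariance. It shows that the whole
near-critical travel time is asymptotically rotation invariant.
\end{abstract}

\maketitle

In the model of Hammersley and Welsh \cite{HW}, a fluid needs a random time
to cross each edge of a lattice, and the wet region divided by time converges
to a deterministic convex set. Garet and Marchand \cite{GM} extended this
shape theorem to a fluid confined to the infinite cluster of Bernoulli
percolation with parameter $p>p_c$. For unit passage times, they obtained an
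asymptotic shape for the chemical distance. They also showed that this shape
remembers the lattice: on $\Z^2$ it has flat edges once $p$ exceeds the
threshold of oriented percolation. Benjamini conjectured that this memory
fades at the critical point, the shape becoming round as $p\downarrow p_c$
(see \cite{Ben,DC,Yao2}).

On the triangular lattice, roundness is known for several other shapes
\cite{DC,Yao1,Yao2}, thanks to the near-critical scaling limit of Garban,
Pete and Schramm \cite{GPS2}. The chemical distance is harder, because that
limit records connections and not lengths. \DJ ankovi\'c, Markering, Miller
and Yuan \cite{DMMY}, building on \cite{AMY,MY}, recently proved that the
chemical distance on the triangular lattice converges \emph{at} $p_c$. They
point out that their proof of tightness carries over to $\Z^2$, and that
convergence there would follow from conformal invariance, which has since
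been announced in \cite{OAI}. The near-critical analogues are stated as
expected results in \cite{Yao3}. In other settings, the order of the
near-critical time constant is known in high dimensions \cite{GHL}, and
roundness is known for sparse random interlacements in dimension at least
five \cite{HLPS}.

Here we prove Benjamini's conjecture for bond percolation on $\Z^2$. If
$\mu_p$ is the norm whose unit ball is the asymptotic shape, then
$$\lim_{p\downarrow 1/2}\frac{\mu_p(x)}{\mu_p(e_1)}=\|x\|_2 .$$
This remains true when the open edges carry dependent and anisotropic passage
times. The only symmetry that we use is the rotation invariance of
\emph{critical crossing probabilities}, due to Duminil-Copin, Kozlowski,
Krachun, Manolescu and Oulamara \cite{DKKMO}. We carry it from connections to
lengths, and from $p=1/2$ to $p>1/2$. Both transfers rest on one local
surgery, in the spirit of van den Berg and Kesten \cite{BK}. For the first,
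we borrow from Gwynne and Miller \cite{GwM} the idea of improving the optimal
constants between two equivalent metrics, and we use a counting argument akin
to that of Ding and Gwynne \cite{DG}. The second combines a variant of the
ratio limit theorem of \cite{GPS} with analytic continuation in $p$.

Section~1 fixes the notation and lists the known results that we use.
Section~2 gives upper bounds on the chemical distance and constructs the
surgery, and Section~3 gives matching lower bounds. In Section~4, we show
that the travel time is asymptotically proportional to a mesoscopic length.
Section~5 establishes rotation invariance near the critical point. The
convergence of the shape is proved in Section~6.

\section{Notation, known estimates and first lemmas}

\subsection*{The model}
In the configuration $\omega$, the edges of $\Z^2$ are independently open
with probability $p\in[1/2,3/4]$. The passage times $\eta=(\eta_e)$ are
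independent of $\omega$. Their law is fixed and satisfies
\begin{itemize}
\item[$(H)$] $\eta$ is translation invariant, has a finite range of
dependence, and takes its values in a bounded interval $[1,b]$.
\end{itemize}
Paths are simple, and loops are erased after a concatenation. A path $\gamma$
has $|\gamma|$ edges and passage time $\ell(\gamma)=\sum_{e\in\gamma}\eta_e$.
The travel time $d(x,y)$ is the infimum of $\ell$ over open paths from $x$ to
$y$. For $\eta\equiv1$ it is the chemical distance.

For $p>1/2$, let $x^*$ be the vertex of the infinite cluster closest to $x$,
ties being broken in a translation invariant way. By \cite{GM} and the
subadditive ergodic theorem, there is a norm $\mu_p$ such that, for
$x\in\Z^2$,
\begin{equation}\label{eq:mu}
\frac{d(0^*,(nx)^*)}{n}\to\mu_p(x)\ \text{ a.s.},\qquad
\mu_p(x)\le \E\, d(0^*,x^*).
\end{equation}
Its unit ball $A_p$ is the asymptotic shape.

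\subsection*{Conventions}
We write $\La_R(x)=x+[-R,R]^2$ and $\La_R=\La_R(0)$. Distances are in the
supremum norm unless they are called Euclidean, and we omit integer parts.
The clusters of a region are formed with the open edges of that region. A
path or cluster \emph{crosses} an annulus if it meets both its boundaries.
We denote by $L=L(p)$ Kesten's characteristic length; it tends to
$L(1/2)=\infty$ as $p\downarrow1/2$. The positive constants $c,C$ may change
from line to line. They never depend on $p$ or on the scale.

\subsection*{Known estimates}
Besides the FKG, BK and Reimer inequalities, we use four facts. For the first
two, see \cite{Kes} and \cite[in particular Section 8.1]{Nol}. For the
exponent $1+c$ in (A2), see Garban's appendix to \cite{SS}, or \cite{BN}.

\smallskip\noindent(A1) \emph{Crossings.} For each $k$, a $kR\times R$
rectangle with $R\le kL$ is crossed lengthwise by an open path with
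probability at least $c(k)$, and likewise by a closed dual path. For $R\ge L$,
a $3R\times R$ rectangle has a lengthwise open crossing with probability at
least $1-Ce^{-cR/L}$.

\smallskip\noindent(A2) \emph{Arms.} Let $\alpha(r,R)$ be the probability, at
$p=1/2$, that two distinct clusters of the annulus $\La_R\setminus\La_r$
cross it. This is the alternating four-arm probability, and we set it to $1$
if $R\le 2r$. For $r\le s\le R$,
$$\alpha(r,s)\alpha(s,R)\asymp\alpha(r,R),\qquad
c(r/R)^{2-c}\le\alpha(r,R)\le C(r/R)^{1+c}.$$
Prescribing macroscopic landing zones for the four arms only costs a constant
factor. If $R\le L(p)$, the same event has probability at most $C\alpha(r,R)$
under any product measure with parameters in $[1/2,p]$, and
$(2p-1)R^2\alpha(1,R)\le C$. Still for $R\le L(p)$, the probability at
parameter $p$ that two distinct clusters of the annulus each contain two
disjoint crossings is at most $C(r/R)^{2+c}$ (six arms).

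\smallskip\noindent(A3) \emph{Roughness} \cite[Theorem 1.3]{AB}. There is
$s>1$ with the following property. For each $\eps>0$ there is $c>0$ such that,
if $KR\le L$, then with probability at least $1-\eps$ no open path in
$\La_{2KR}$ of diameter at least $KR$ can be covered by fewer than $cK^s$
squares of side $R$. The hypothesis of \cite{AB} follows from (A1).

\smallskip\noindent(A4) \emph{Rotations.} A \emph{quad} is a topological
rectangle. It is crossed if an open path inside it joins its two marked
sides. Let $p=1/2$, let $Q_1,\dots,Q_m$ be polygonal quads and let
$\theta\in\R$. The total variation distance between the joint laws of the
crossing indicators of $(nQ_j)_j$ and of $(ne^{i\theta}Q_j)_j$ tends to $0$
as $n\to\infty$. This is \cite[Theorem 1.2]{DKKMO}, since crossing events are
continuity sets for every subsequential scaling limit \cite{SS}.

\subsection*{Sums along a path}
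The next lemma is a greedy lattice animal bound in the manner of
\cite{CGGK}. Diagonal neighbours are adjacent here.

\begin{lemma}\label{lem:animal}
Let $(Y_z)_{z\in\Z^2}$ be nonnegative, with bounded range of dependence and
$\|Y_z\|_4\le y$. For $K\ge2$, there is a variable $\Xi$, with
$\|\Xi\|_q\le C_q\log K$ for all $q$, such that every connected
$\Gamma\subset\La_K\cap\Z^2$ satisfies
$$\sum_{z\in\Gamma}Y_z\le Cy|\Gamma|+\Xi\max_{z\in\La_K}Y_z.$$
The constants only depend on the range.
\end{lemma}

\begin{proof}
Let $N_j(\Gamma)$ count the $z\in\Gamma$ with $Y_z>2^jy$, and tile $\Z^2$ by
squares of side $4^j$. A tile contains on average at most one such site. By
H\"older's inequality over sublattices, the number $N$ of such sites in $k$
given tiles satisfies $\E e^N\le e^{Ck}$. The set $\Gamma$ meets a connected
family of $k\le C(1+4^{-j}|\Gamma|)$ tiles, and there are at most $K^2C^k$
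such families. Hence $N_j(\Gamma)\le C4^{-j}|\Gamma|+\Xi_j$ for all $\Gamma$,
where $\P(\Xi_j>C\log K+t)\le e^{-t}$. For the first $j_0$ with
$4^{j_0}\ge K$, the box $\La_K$ meets boundedly many tiles, so we may assume
that $N_j(\Gamma)\le\Xi_{j_0}$ for all $j\ge j_0$. To conclude, bound the sum
by $y|\Gamma|+\sum_j2^{j+1}yN_j(\Gamma)$, where $j\ge0$ and $2^jy<\max Y_z$.
\end{proof}

We apply this lemma to paths in a box of radius $Kr$, observed at scale $r$.
The letter $W$ then stands for any nonnegative variable that does not depend
on the path and satisfies $\|W\|_q\le C_qK^{1/10}$ for all $q$. If the $Y_z$
have bounded moments of all orders, the last term in the lemma is of this
kind.

\begin{defi}
For $r\ge1$ and $x\in\Z^2$:
\begin{itemize}
\item $X_r(x)$ is the largest chemical distance within $\La_{2r}(x)$ between
two vertices that are connected within $\La_r(x)$;
\item $V_r(x)$ is the least number of edges of an open crossing of
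$\La_r(x)\setminus\La_{r/2}(x)$, or $+\infty$ if there is none;
\item $J_r(x)$ is the largest number of edge-disjoint open crossings of this
annulus.
\end{itemize}
We omit $x$ when $x=0$. For a path $\gamma$, we let $\Gamma_r(\gamma)$ be the
connected set of those $z\in\Z^2$ such that $\gamma$ meets $\La_{r/2}(rz)$.
\end{defi}

By (A1) and the BK inequality, $J_r$ has an exponential tail, uniformly in
$r\le L$. To \emph{cut $\gamma$ at scale $r$} is to divide it into pieces,
each of which starts in some $\La_{r/2}(rz)$ and stops on reaching
$\partial\La_r(rz)$ or the end of $\gamma$. If $\gamma$ is open, at most
$1+J_r(rz)$ pieces correspond to a given $z$. The ends of $\gamma$ are thus
joined, within distance $3r$ of $\gamma$, by an open path $\gamma'$ with
\begin{equation}\label{eq:cover}
|\gamma'|\le\sum_{z\in\Gamma_r(\gamma)}(1+J_r(rz))X_r(rz).
\end{equation}

\subsection*{Clean sets}
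\begin{defi}
Fix a scale $\rho\le L$ and numbers $\delta_1,\delta_2,\delta_3>0$ with
$100\delta_1<\delta_2$, $100\delta_2<\delta_3$ and $100\delta_3<1$. A set $Z$
is \emph{clean} if, for $i=1,2$ and every $x\in Z$, at most one cluster of
$\La_{\delta_{i+1}\rho}(x)$ joins $\La_{10\delta_i\rho}(x)$ to
$\partial\La_{\delta_{i+1}\rho}(x)$. Two vertices are \emph{linked} if they
are connected within $\La_{\delta_3\rho}(x)$ for some $x\in Z$.
\end{defi}

Let $Z$ be a union of boundedly many segments of length $O(\rho)$. By (A2),
it fails to be clean with probability at most
$C\sum_i\delta_i^{-1}(\delta_i/\delta_{i+1})^{1+c}$. Whatever $\delta_3$ is,
we can make this as small as we wish by choosing $\delta_2$ and then
$\delta_1$. The following observation is immediate from the definition.

\begin{lemma}\label{lem:clean}
Let $Z$ be clean, and let $x,y\in Z$ lie on open paths of diameter larger
than $2\delta_3\rho$. If $x$ and $y$ are not linked, then
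$\|x-y\|_\infty>10\delta_2\rho$, and the ends of any open path from
$\La_{10\delta_1\rho}(x)$ to $\La_{10\delta_1\rho}(y)$ are linked to $x$ and
$y$ respectively.
\end{lemma}

\section{Upper bounds on the chemical distance and a local surgery}

For a power of two $R\le L$, our unit of length at scale $R$ is
$$S(R)=\max\{(R/r)^{1/3}\,\E X_r:\ r\le R,\ r\text{ a power of two}\}.$$
For other $R$, we use the largest power of two below $R$. The function $S$
depends on $p$. It satisfies $S\ge c$ and $S(2R)\ge2^{1/3}S(R)$.

\begin{lemma}\label{lem:moments}
For $R\le L$ and $k,q\ge1$, we have $\|X_{kR}\|_q\le C_qk^2S(R)$. In
particular, $S(2R)\le CS(R)$.
\end{lemma}

\begin{proof}
By \eqref{eq:cover}, it suffices to show that
$\P(X_R>\lambda S(R))\le\lambda^{-q}$ for powers of two $R$, integers $q>10$
and $\lambda\ge\lambda_0(q)$. We use induction on $R$. Let $K$ be the power of
two with $K\le\lambda^{1/10}<2K$. If $R<10K$, then
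$X_R\le CK^2<\lambda S(R)$. Otherwise, apply \eqref{eq:cover} with $r=R/K$.
Among the $O(K^2)$ sites involved, we exclude three events:
\begin{itemize}
\item some $1+J_r$ exceeds $K^{1/12}$, which has probability at most
$CK^2e^{-cK^{1/12}}$;
\item some $X_r$ exceeds $\lambda K^{1/5}S(r)$, which has probability at most
$CK^{2-q/5}\lambda^{-q}$ by induction;
\item $X_r$ exceeds $\lambda^{3/4}S(r)$ at $2q+2$ sites with disjoint boxes,
which has probability at most $(CK^2\lambda^{-3/4})^{2q+2}$ by Markov's
inequality.
\end{itemize}
For large $\lambda$, these probabilities add up to less than $\lambda^{-q}$.
Outside the three events,
$$X_R\le K^{1/12}\big(C_q\lambda K^{1/5}+CK^2\lambda^{3/4}\big)S(r)
\le\lambda K^{1/3}S(r)\le\lambda S(R).\qedhere$$
\end{proof}

We note two consequences. By a union bound, the following holds with
probability tending to $1$ as $\delta\to0$, uniformly in $\rho\le L$:
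\begin{equation}\label{eq:small}
\parbox{0.85\textwidth}{any two vertices connected in a box of radius
$\delta\rho$ inside $\La_{3\rho}$ are joined, within distance
$10\delta\rho$, by an open path with at most $\delta^{1/4}S(\rho)$ edges.}
\end{equation}
In particular, links are short. Next, a $3r\times r$ rectangle has a
lengthwise open crossing with at most $CS(r)$ edges, with probability at
least $c$. Indeed, it suffices to cross a longer and thinner rectangle, and
to apply \eqref{eq:cover} at scale $r/20$ with Markov's inequality. By the
FKG inequality, such short crossings can be assembled into circuits and
corridors.

\begin{defi}
A \emph{gate} in $B=\La_\rho$ consists of a rectangle
$Q\subset\La_{\rho/3}$, a width $w\le\rho/100$, and two points
$t_1,t_2\in\partial Q$ at distance at least $20w$. Its \emph{shape} is
$(Q,w,t_1,t_2)/\rho$. Let $Q^+$ be the $w$-neighbourhood of $Q$. A
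\emph{bridge} is an open path in $Q$ from $\La_w(t_1)$ to $\La_w(t_2)$. A
\emph{passage} is an open path in $Q^+$ from $\La_{3w}(t_1)$ to
$\La_{3w}(t_2)$.

Let $\gamma_1,\gamma_2$ be open paths that start outside $\La_{2\rho}$ and
meet $B$ only at their last vertices $a_1,a_2$. The configuration $\omega$,
with these two \emph{arms}, is \emph{operable} if $\partial B$ is clean and
$a_1,a_2$ are not linked.
\end{defi}

The surgery joins the two arms through the gate, and creates no other
connection.

\begin{lemma}[surgery]\label{lem:surgery}
Fix the shape of a gate, the $\delta_i$, a number $c_0>0$, and then a small
enough ratio $h/\rho$. Let $\rho\le L$ be large, and let $G$ be an event
depending on $Q^+$ with $\P(G)\ge c_0$. Let $\sigma$ have law $\P(\cdot\mid G)$
and be independent of $\omega$. An operable $\omega$ has a random
modification $\omega'$ inside $\La_{2\rho}$ with the following properties.
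\begin{enumerate}
\item[(i)] If $\mathcal A$ is a set of operable configurations, each with a
chosen pair of arms, then
$\P(\omega\in\mathcal A,\ \omega'\in\cdot)\le C\,\P(\cdot)$. Here $C$ only
depends on the fixed data.
\item[(ii)] The arms and the $\sigma$-open edges of $Q$ are open in $\omega'$.
For $i=1,2$, there is a connected $\omega'$-open set
$\Sigma_i\subset\La_{2\rho}$ that meets $\gamma_i$ and every bridge of
$\sigma$. It has at most
$$C_0\big(S(\delta_1\rho)+S(w)\big)+C_1(\rho/h)S(h)$$
edges, where $C_0$ is universal and $C_1$ does not depend on $h$.
\item[(iii)] If $\pi$ is $\omega'$-open and has both ends outside
$\La_{2\rho}$, then either
\begin{enumerate}
\item[(a)] replacing at most two subpaths of $\pi$ by links of $\omega$ gives
an $\omega$-open path avoiding $\La_{\rho/2}$; or
\item[(b)] some subpath of $\pi$ inside $B$ joins $\Sigma_1$ to $\Sigma_2$ and
contains a passage of $\sigma$.
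\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
Round $a_i$ to a point $a_i'$ of a $\delta_1\rho$-net of $\partial B$, and put
$A_i=\La_{3\delta_1\rho}(a_i')$. By Lemma~\ref{lem:clean}, $A_1$ and $A_2$ are
at distance more than $9\delta_2\rho$. For each of the finitely many pairs
$(a_1',a_2')/\rho$, fix polygonal arcs $\xi_1,\xi_2$ in the interior of
$B\setminus Q$. We ask that $\xi_i$ join the interior of
$\La_{\delta_1\rho}(a_i')$ to that of $\La_w(t_i)$, and that the two compact
sets $A_i\cup\xi_i\cup\La_{3w}(t_i)$ be disjoint. Take $100h$ smaller than
$w$, than $\delta_1\rho$, than the distance between these two sets, and than
the distance from the arcs to $Q\cup\partial B$.

Let $U_i$ and $U_i^+$ be the neighbourhoods of $\xi_i$ of radii $10h$ and
$20h$. Let $E_i$ be the event that an open path in $U_i$, with at most
$C_1(\rho/h)S(h)$ edges, joins $\La_{\delta_1\rho}(a_i')$ to $\La_w(t_i)$. Its
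probability is bounded below in terms of the fixed data. Let $F_i$ be the
event that $U_i^+$ contains an open path of diameter at least $\rho/10$. By
(A1), $\P(F_i)\le1/2$ if $h/\rho$ is small. By the BK inequality,
$E_i'=E_i\setminus(E_i\circ F_i)$ has probability at least $\P(E_i)/2$. On
$E'_i$, every path realizing $F_i$ meets every path realizing $E_i$.

We obtain $\omega'$ by four successive operations.
\begin{enumerate}
\item Replace the configuration on $Q^+$ by $\sigma$.
\item Resample it on each $U_i^+$, conditionally on $E_i'$.
\item In each of the four annuli
$\La_{2\delta_1\rho}(a_i')\setminus\La_{\delta_1\rho}(a_i')$ and
$\La_{2w}(t_i)\setminus\La_w(t_i)$, open some edges so as to create a short
open circuit.
\item Let $H$ be the union of $Q$, the $U_i$, the $\La_{2\delta_1\rho}(a_i')$
and the $\La_{2w}(t_i)$. Close some edges of $B\setminus H$, so that this
region contains no open path of diameter $h$.
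\end{enumerate}
In the last two operations we use the monotone coupling, given by the FKG
inequality, between the product measure on the region and this measure
conditioned on the desired event. By (A1), all the events involved have
probability bounded below. So, for given $a_1',a_2'$, each operation is a
Markov kernel that sends $\P$ to a measure at most $C\P$. This proves (i). For
(ii), let $\Sigma_i$ consist of a path realizing $E_i$ and the two circuits
around its ends.

We turn to (iii). Let $N$ be the $h$-neighbourhood of $H$, and let $O$ be the
$h$-neighbourhood of the complement of $B$. By operation (4), $\pi$ lies in
$N\cup O$. Outside $A_1\cup A_2$, the sets $N$ and $O$ are separated, and
$\omega'\le\omega$ on $O$. If $\pi$ avoids $A_1\cup A_2$, then (a) holds.

Otherwise, say that $\pi$ meets $A_1$ first, and let $u_1,v_1$ be its first
and last visits to $A_1$. If it does not visit $A_2$ after $v_1$, its parts
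before $u_1$ and after $v_1$ lie in $O$ and are $\omega$-open. By cleanness,
$u_1$ and $v_1$ are linked, and (a) holds. If it does, let $u_2,v_2$ be its
first and last visits to $A_2$ after $v_1$. If $\pi[v_1,u_2]\subset O$, then
$u_i$ is linked to $v_i$ for $i=1,2$, and (a) holds again.

There remains the case $\pi[v_1,u_2]\subset N$. This path goes from the
$h$-neighbourhood of $U_1\cup\La_{2w}(t_1)$ to that of $U_2\cup\La_{2w}(t_2)$.
Between the two it stays within $h$ of $Q$, in a region where
$\omega'\le\sigma$, so it contains a passage of $\sigma$. Before it first
enters $\La_{\rho/2}$, it crosses $\La_{9\rho/10}\setminus\La_{\rho/2}$ inside
$U_1^+$. This crossing was already open after operation (2), so it meets
$\Sigma_1$. In the same way, the path meets $\Sigma_2$ after its last visit to
$\La_{\rho/2}$. Hence (b) holds.
\end{proof}

\section{Lower bounds on the chemical distance}

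We now show that all crossings at scale $R$ have length at least of order
$S(R)$. At $p=1/2$, estimates of this kind are in \cite{DMMY}. We need them
up to the scale $L(p)$. Call a power of two $R$ \emph{attained} if
$S(R)=\E X_R$.

\begin{lemma}\label{lem:slow}
Let $\rho=16R\le L$, where $R$ is large and attained. There is a gate in
$\La_\rho$, with shape in a fixed finite list, for which the following event
has probability at least $c$: some bridge has at most $CS(\rho)$ edges, and
every passage has at least $cS(\rho)$ edges.
\end{lemma}

\begin{proof}
Write $S=S(R)$. By Lemma~\ref{lem:moments} and the Paley--Zygmund inequality,
$X_R\ge S/2$ with probability at least some $c_0>0$. Let $u,v$ realize $X_R$,
and let $D(t)$ be their chemical distance within $\La_{tR}$. We choose
constants one after the other, discarding each time an event of probability
at most $c_0/10$. The numbers $\eps_1>\eps_2>\eps_3$ are small powers of two.
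\begin{itemize}
\item By \eqref{eq:cover}, choose $C'$ such that $D(3/2)\le C'S$.
\item Choose $\eps_1$ such that \eqref{eq:small}, for boxes of radius
$\eps_1R$, provides paths with at most $S/16$ edges.
\item Take $\eps_2\le\eps_1/(100C')$. Choose $N$ such that $\La_{2R}$ contains
at most $N$ edge-disjoint open paths of diameter at least $\eps_2R$.
\item Put $c'=1/(4N)$, and take $\eps_3\le c'/(8C')$.
\item Let $Z$ be the grid of lines of mesh $\eps_3R$ in $\La_{2R}$. Choose
$\delta_3\ll\eps_3$ such that \eqref{eq:small} realizes all links with at most
$c'S/4$ edges. Choose $\delta_2,\delta_1$ such that $Z$ is clean.
\end{itemize}
There is a multiple $t\in[3/2,2)$ of $\eps_3$ with
$D(t)-D(t+\eps_3)\le c'S/4$. Let $\gamma$ realize $D(t)$, so that
$S/2\le|\gamma|\le C'S$. Shift the grid of mesh $\eps_1R$ diagonally by
multiples of $\eps_2R$. By averaging, there is a shift for which at most $S/8$
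edges of $\gamma$ lie within $\eps_2R$ of the grid. Split $\gamma$ at its
visits to this grid. The first and last pieces have at most $S/16$ edges each.
The pieces of diameter less than $\eps_2R$ have at most $S/8$ edges in all.

Hence some other piece has at least $c'S$ edges. It lies in a rectangle $Q$,
the intersection of a cell with $\La_{tR}$, and its ends $x,y$ are on
$\partial Q\subset Z$. By the choice of $t$, their chemical distance within
$\La_{(t+\eps_3)R}$ is at least $3c'S/4$. In particular, they are not linked.
Put $w=\delta_1\rho$, and round $x,y$ to points $t_1,t_2$ of a $w$-net of
$\partial Q$. The piece is a bridge. By Lemma~\ref{lem:clean}, every passage
has at least $c'S/4$ edges. Only boundedly many gates can arise in this way,
so one of them has the required probability.
\end{proof}

\begin{theorem}\label{th:lower}
For every $\eps>0$, there is $c>0$ such that $\P(V_R\le cS(R))\le\eps$ for all
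$R\le L$. Moreover, for $R\le L$ and $K\ge2$,
\begin{align}
|\gamma|&\ge cS(R)\big(|\Gamma_R(\gamma)|-W\big)
&&\text{for all open paths }\gamma\subset\La_{KR},\label{eq:lower}\\
S(KR)&\ge cK^{1+c}S(R)&&\text{if }KR\le L.\label{eq:super}
\end{align}
\end{theorem}

\begin{proof}
The first claim is trivial for bounded $R$. Call a power of two $R$ a
\emph{record} if $S(r)\le(r/R)^{2/3}S(R)$ for all smaller powers of two $r$.
In Steps 1 to 3, $R$ is a large record.

\step1 Along powers of two, $\log_2(S(r)/r^{1/3})$ only increases at attained
scales, and then by at most $C$. It increases by at least $k/3$ between
$2^{-k}R$ and $R$. So at least $ck$ of these scales are attained.

\step2 For $s'<s\le R/100$ and $\tau>0$, let $F(s,s',\tau)$ be the following
event. There are two crossing clusters $\cC_1,\cC_2$ of
$\La_{2s}\setminus\La_s$ whose chemical distance $T$ within $\La_{2s}$ is at
most $\tau$, and there is $x\in\La_{s/4}$ such that every open path joining
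them in $\La_{2s}$ meets $\La_{s'}(x)$. We claim that, for fixed $s/R$, the
event
$$F=F\big(s,\ 2^{-k}R/100,\ S(2^{-k}R)\big)$$
has arbitrarily small probability if $k$, and then $R$, are large.

The number of crossing clusters of the annulus is tight. We may therefore
assume that $\cC_1,\cC_2$ are given functions of the configuration in the
annulus. Let $\mathcal R$ be the set of $\rho\in[2^{-k}R,s/10]$ such that
$\rho/16$ is attained. By Step 1, $|\mathcal R|\ge ck$ for large $k$, with a
universal $c$. Let $z_\rho(x)$ be the point of $(\rho/8)\Z^2$ closest to $x$,
and let $B_\rho(x)=\La_\rho(z_\rho(x))$.

Choose the $\delta_i$ so that the boundary of a box of radius $\rho$ fails to
be clean with probability at most $\eps_0$. For a given $x$, these events are
independent for distinct $\rho$. There are at most $C4^k$ sequences
$(z_\rho(x))_\rho$. Thus, outside an event of probability
$C8^k\eps_0^{ck/2}$, every $x$ has $\partial B_\rho(x)$ clean for at least half
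of the $\rho\in\mathcal R$. We fix $\eps_0$ so that this probability tends to
$0$ with $1/k$.

Suppose that $F$ occurs with the point $x$, and that $\partial B_\rho(x)$ is
clean. Take as arms the parts of a shortest path from $\cC_1$ to $\cC_2$
before its first visit and after its last visit to $B_\rho(x)$. Their ends are
not linked, since a link avoids $\La_{s'}(x)$. Perform the surgery with the
gate and the event of Lemma~\ref{lem:slow}. For the same reason, case (a) is
impossible for a path from $\cC_1$ to $\cC_2$. So, in $\omega'$,
$$T\in I_\rho=[cS(\rho),CS(\rho)],$$
and every shortest path has at least $cS(\rho)$ edges in $B_\rho(x)$. Given
$\omega'$, this leaves boundedly many possibilities for $z_\rho(x)$. By
Lemma~\ref{lem:surgery}(i),
$$\P\big(F,\ \partial B_\rho(x)\text{ is clean}\big)\le C\,\P(T\in I_\rho).$$
As $S$ grows geometrically, the intervals $I_\rho$ have bounded overlap.
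Summing over $\rho\in\mathcal R$ gives $\P(F)\le C/k+C8^k\eps_0^{ck/2}$, which
proves the claim.

\step3 By Menger's theorem and the BK inequality, there is $m$ such that, with
probability at least $1-\eps/2$, some set of at most $m$ edges of
$\La_{7R/8}\setminus\La_{5R/8}$ meets all open crossings of this annulus.
Consider scales $s_0=R/100\gg s_1\gg\dots\gg s_{m^2+1}$. For some $j\le m^2$,
no two of these edges are at a distance in $(s_{j+1},20s_j]$. They then form
groups, at mutual distance more than $20s_j$, each contained in a box
$\La_{2s_{j+1}}(x)$. Surround each group by a box $\La_{2s_j}(y)$, where
$y\in(s_j/4)\Z^2$ and $x\in\La_{s_j/4}(y)$. These boxes are disjoint.

Suppose that $V_R\le\tau$, and let $\gamma$ realize $V_R$. Consider the maximal
subpaths of $\gamma$ in these boxes. If the ends of each one were connected in
$\La_{2s_j}(y)\setminus\La_{2s_{j+1}}(x)$, we would get a crossing that avoids
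all our edges. Hence the translate of $F(s_j,2s_{j+1},\tau)$ by some $y$
occurs, and
$$\P(V_R\le\tau)\le\frac\eps2+\sum_{j\le m^2}C(R/s_j)^2\,
\P\big(F(s_j,2s_{j+1},\tau)\big).$$
By Step 2, we can choose $s_1/R,s_2/R,\dots$ in turn, and finally $\tau/S(R)$,
so that the sum is at most $\eps/2$. This proves the first claim for records.

\step4 The first claim at a scale $R$ implies \eqref{eq:lower} at that scale.
Indeed, apply Lemma~\ref{lem:animal} to the indicators of
$\{V_R(Rz)\le cS(R)\}$, with $\eps$ small. At least
$|\Gamma_R(\gamma)|/2-W$ sites of $\Gamma_R(\gamma)$ have $V_R(Rz)>cS(R)$.
Unless $|\Gamma_R(\gamma)|\le C$, the path crosses all their annuli, and a
fixed proportion of these annuli are disjoint.

With probability at least $c$, two vertices at distance $KR$ are connected in
$\La_{KR}$. Together with \eqref{eq:lower} and (A3), this gives
\eqref{eq:super} when $R$ is a record. So, for a fixed large power of two $K$,
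we have $S(KR)>K^{2/3}S(R)$, and there is another record in $(R,KR]$, provided
that $KR\le L$. As $1$ is a record, every large $R\le L$ has a record $R'$ in
$[R/(10K),R/10]$. A crossing at scale $R$ crosses one of boundedly many annuli
of scale $R'$. The first claim follows for all $R$, and so do
\eqref{eq:lower} and \eqref{eq:super}.
\end{proof}

\section{Comparison of the travel time with a mesoscopic length}

Let $m_r(\gamma)$ be the least number of consecutive pieces of
\emph{Euclidean} diameter at most $r$ into which a curve $\gamma$ can be
divided. This number is rotation invariant. We compare the two lengths
$$\ell_1(\gamma)=\ell(\gamma),\qquad \ell_2(\gamma)=S(r)\,m_r(\gamma).$$
Both are subadditive, and neither increases under loop erasure. Cutting a path
in two increases its total length by at most $S(r)$.

\begin{theorem}\label{th:compare}
There is a constant $C$ with the following property. Given $\eps>0$ and $M$,
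let $r$ and $n/r$ be large enough, with $n\le L$. Then there is a number
$a\in[1/C,C]$ such that, with probability at least $1-\eps$, the ends of every
open path $\gamma\subset\La_{Mn}$ are joined, within distance $\eps n$ of
$\gamma$, by open paths $\gamma'$ and $\gamma''$ with
$$a\,\ell_2(\gamma')\le(1+\eps)\ell_1(\gamma)+\eps S(n),\qquad
\ell_1(\gamma'')\le(1+\eps)\,a\,\ell_2(\gamma)+\eps S(n).$$
\end{theorem}

\begin{proof}
Suppose not, and take a sequence of counterexamples $(p,r,n)$ with
$r\to\infty$ and $n/r\to\infty$. Limits are taken along a fixed free
ultrafilter, and ``w.h.p.'' means with probability tending to $1$. In this
proof, a \emph{scale} is a sequence $R$ with $r\ll R\ll n$. For
$\{i,j\}=\{1,2\}$, consider the inequality
\begin{equation}\label{eq:P}
\ell_j(\gamma')\le A\,\ell_i(\gamma)+\zeta S(R),
\end{equation}
where $\gamma'$ is an open path with the same ends as $\gamma$. We define two
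properties.
\begin{itemize}
\item $\cP_{ij}(A,R)$: for all $M,\zeta>0$, w.h.p.\ every open
$\gamma\subset\La_{MR}$ has a path $\gamma'$ within distance $\zeta R$ of it
that satisfies \eqref{eq:P}.
\item $\cW_{ij}(A,R)$: for all $\zeta>0$, w.h.p.\ every open
$\gamma\subset\La_R$ has a path $\gamma'\subset\La_{3R}$ that satisfies
\eqref{eq:P}.
\end{itemize}
The first implies the second.

\step1 \emph{The lengths are equivalent.} Cutting at scale $r/3$ and using
Lemma~\ref{lem:animal}, we get $m_r(\gamma)\le C|\Gamma_{r/3}(\gamma)|+W$. By
\eqref{eq:lower}, all open paths in $\La_{MR}$ therefore satisfy
\begin{equation}\label{eq:l2}
\ell_2(\gamma)\le C|\gamma|+S(r)W.
\end{equation}
Conversely, $|\Gamma_r(\gamma)|\le Cm_r(\gamma)$. So \eqref{eq:cover} and
Lemma~\ref{lem:animal} provide a nearby $\gamma'$ with
$\ell_1(\gamma')\le C\ell_2(\gamma)+S(r)W$. The error $S(r)W$ is $o(S(R))$ in
every $L^q$. Thus $\cP_{12}(C,R)$ and $\cP_{21}(C,R)$ hold at every scale.

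Define $X^k_R$ and $V^k_R$ like $X_R$ and $V_R$, but with the length $\ell_k$.
It follows that, in the limit and at every scale, Lemma~\ref{lem:moments},
\eqref{eq:small} and Theorem~\ref{th:lower} hold for both lengths.

\step2 \emph{If $\cW_{ij}(A,R)$ holds, so does $\cP_{ij}(A',R')$, for all
$A'>A$ and $R\ll R'\le n$.} Let $Y_zS(R)$ be the least nonnegative error term
for which \eqref{eq:P} can be achieved in $\La_{3R}(Rz)$, for all open paths
in $\La_R(Rz)$. Then $Y_z\to0$ in probability, and $Y_zS(R)\le X^j_R(Rz)$.
Hence $(1+J_R(Rz))Y_z$ has bounded moments and tends to $0$ in $L^4$. Cut
$\gamma\subset\La_{MR'}$ at scale $R$, and replace each piece. By
Lemma~\ref{lem:animal}, and by \eqref{eq:lower} for $\ell_i$,
$$\ell_j(\gamma')\le A\ell_i(\gamma)+o(S(R))|\Gamma_R(\gamma)|+S(R)W
\le(A+o(1))\ell_i(\gamma)+S(R)W.$$
This proves the assertion, since $S(R)W=o(S(R'))$.

Let $A_{ij}\le C$ be the infimum of the $A>0$ such that $\cP_{ij}(A,R)$ holds
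at some scale. If $A_{12}A_{21}\le1$, choose $a\in[1/C,C]$ with $A_{21}\le a$
and $aA_{12}\le1$. Taking $R'=n$ above contradicts the choice of our sequence.

So assume that $A_{12}A_{21}>1$. Take $a_{ij}\in(A_{ij},A_{ij}+1)$, and a
scale $R$ at which $\cP_{12}(a_{12},R)$ and $\cP_{21}(a_{21},R)$ both hold. We
will prove $\cW_{ij}(a_{ij}-\kappa,R)$ for one of the two pairs $(i,j)$, with
a constant $\kappa>0$ that does not depend on $a_{12},a_{21}$ or $R$. When
$a_{ij}<A_{ij}+\kappa/2$ for both pairs, this contradicts the definition of
$A_{ij}$.

Put $\rho=R/K$. The large constant $K$ will tend to infinity after the limit
along the ultrafilter. The constants below do not depend on it.

\step3 \emph{A gate in which one of the two bounds is not sharp.} Let
$\rho'=\eps_0\rho$, with $\eps_0$ to be chosen later. For $s\in[0,1]$, put
$$Q_s=[-(2-s)\rho',(2-s)\rho']\times[-(1+s)\rho',(1+s)\rho'].$$
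Let $D_k(s)$ be the least $\ell_k$-length of a left-right open crossing of
$Q_s$; it decreases with $s$. With probability at least $c$, we have
$cS(\rho')\le D_k(1)\le D_k(0)\le CS(\rho')$ for $k=1,2$. On this event, for
any small $\eps'$, there is a multiple $s$ of $\eps'$ such that
$D_k(s)-D_k(s+\eps')\le C\eps'S(\rho')$ for $k=1,2$. Moreover,
$$(a_{12}D_1-D_2)+a_{12}(a_{21}D_2-D_1)=(a_{12}a_{21}-1)D_2 .$$
So $a_{ij}D_i(s)-D_j(s)\ge3c_1S(\rho')$ for one pair $(i,j)$, where $c_1>0$
only depends on $A_{12}A_{21}$. Fix $\eps'$ so small that
$a_{ij}D_i(s+\eps')-D_j(s)\ge2c_1S(\rho')$.

Take $Q=Q_s$, and take $w\le\eps'\rho'/10$ such that $S(w)/S(\rho')$ is much
smaller than $c_1$. Round the ends of a path realizing $D_j(s)$ to points
$t_1,t_2$ of a $w$-net of the vertical sides. Every passage contains a
crossing of $Q_{s+\eps'}$. Finally, round $D_j(s)$ up to a multiple $\tau$ of
$c_1S(\rho')$. There are boundedly many possible outcomes. We thus find a
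deterministic pair $(i,j)$, a gate and a number $\tau\le CS(\rho')$ such that
$$G=\{\text{some bridge has }\ell_j\le\tau,\text{ and every passage has }
a_{ij}\ell_i\ge\tau+c_1S(\rho')\}$$
has probability at least $c_2>0$. Neither $c_1$ nor $c_2$ depends on $\eps_0$.
We fix a pair $(i,j)$ that occurs for arbitrarily large $K$, and only consider
such $K$.

\step4 \emph{Good sites.} Call $z\in\rho\Z^2$ \emph{good} if, for $k=1,2$:
\begin{enumerate}
\item[(g1)] at most one cluster of $\La_{K_0\rho}(z)$ joins $\La_{3\rho}(z)$ to
$\partial\La_{K_0\rho}(z)$;
\item[(g2)] $X^k_{K_0\rho}(z)\le C_3S(\rho)$ and $V^k_\rho(z)\ge c_3S(\rho)$;
\item[(g3)] $\P(G\mid\eta)\ge c_2/2$ for some translate of the gate by a vector
of $z+10\rho'\Z^2$ that lies in $\La_{\rho/3}(z)$;
\item[(g4)] $\partial\La_\rho(z)$ is clean, and linked vertices are joined in
$\La_{2\rho}(z)$ by open paths with $\ell_k\le c_3S(\rho)/10$.
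\end{enumerate}
By (A2), condition (g1) fails with probability $O(K_0^{-1-c})$. The translates
in (g3) are independent, and each is suitable with probability at least
$c_2/2$. Choosing $K_0$, then $C_3$ and $c_3$, then $\eps_0$, and then the
$\delta_l$, we can therefore make $K_0\,\P(z\text{ is not good})$ as small as
we wish. We also take $S(\rho')/S(\rho)$ much smaller than $c_3$. By
\eqref{eq:super}, we can take $\delta_1$ and $h/\rho$ so small that the bound
in Lemma~\ref{lem:surgery}(ii) is much smaller than $c_1S(\rho')$.

Call $y\in\Z^2$ \emph{bad} if $\La_{K_0\rho}(K_0\rho y)$ contains more than
$K_0/10$ sites that are not good. These events have small probability by
Markov's inequality, and their range of dependence is universal. By
Lemma~\ref{lem:animal}, at most $|\Gamma_{K_0\rho}(\gamma)|/2+W$ points of
$\Gamma_{K_0\rho}(\gamma)$ are bad. If $\gamma$ has diameter more than
$2K_0\rho$, the box of each other point contains a good $z$ such that $\gamma$
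meets $\La_{\rho/2}(z)$.

\step5 \emph{Reduction to fixed ends.} Fix $\zeta>0$ and
$\kappa<A_{ij}/2$. For two boxes $O_1,O_2$, let $T_i$ be their
$\ell_i$-distance within $\La_R$, and let $T_j$ be their $\ell_j$-distance
within $\La_{2R}$. Put
$$H=(a_{ij}-\kappa)T_i-T_j,$$
with $H=+\infty$ if $T_i=+\infty$. We claim that it suffices to prove
\begin{equation}\label{eq:goal}
\lim\P\big(H\le-\zeta S(R)/2\big)=0
\end{equation}
whenever the boxes $O_1/R$ and $O_2/R$ are fixed.

Indeed, let $Z$ be a grid of lines whose mesh is a small multiple of $R$.
Choose parameters of cleanness at scale $R$, unrelated to those of Step 4.
Outside an event of arbitrarily small probability, $Z$ is clean, and vertices
that are linked or connected in a cell are at $\ell_j$-distance at most
$\zeta S(R)/10$. Let $\gamma\subset\La_R$ violate
$\cW_{ij}(a_{ij}-\kappa,R)$ for this $\zeta$. Then $\gamma$ meets $Z$, and its
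first and last points $x,y$ on $Z$ satisfy the assumptions of
Lemma~\ref{lem:clean}. Let $O_1\ni x$ and $O_2\ni y$ be boxes of a tiling of
mesh $\delta_1R$. We have $T_i\le\ell_i(\gamma)$. The ends of $\gamma$ are
joined in $\La_{3R}$ by a path with $\ell_j\le T_j+4\zeta S(R)/10$. So
$H\le-\zeta S(R)/2$ for one of finitely many pairs of boxes, and the claim
follows.

\step6 \emph{Counting.} Suppose that $H\le t\le-\zeta S(R)/4$. Then
$T_j\ge cT_i$, and $T_j/S(\rho)\ge c\zeta K^{1+c}$ by \eqref{eq:super}. Let
$\gamma$ realize $T_i$ and meet $O_1\cup O_2$ only at its ends. Cutting it at
scale $K_0\rho$ gives $T_j\le CS(\rho)(|\Gamma_{K_0\rho}(\gamma)|+W)$.

Call $z$ \emph{usable} if it is good, if $\gamma$ meets $\La_{\rho/2}(z)$, and
if $z$ is farther than $10K_0\rho$ from
$\partial\La_R\cup\partial O_1\cup\partial O_2$. The last condition excludes
$O(K)$ sites. Outside an event whose probability $o_K(1)$ vanishes as
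$K\to\infty$, the variables $W$ here and in Step 4 are at most $K$. There are
then at least $cT_i/S(\rho)$ usable sites.

Let $z$ be usable, and let $B=\La_\rho(z)$. Take as arms the parts of $\gamma$
before its first visit and after its last visit to $B$. The part in between
has $\ell_i\ge c_3S(\rho)$. By (g4) and the optimality of $\gamma$, the ends of
the arms are not linked. Conditionally on $\eta$, perform the surgery with the
gate given by (g3), and mark with a prime the quantities computed in
$\omega'$.

Call a configuration \emph{regular} if it satisfies \eqref{eq:l2} and the
conclusions of $\cP_{12}(a_{12},R)$ and $\cP_{21}(a_{21},R)$ in $\La_{2R}$,
with errors $o(S(\rho))$ in length and $o(\rho)$ in position. For suitable
error terms, this holds w.h.p. By Lemma~\ref{lem:surgery}(i), we may neglect
the event that $\omega'$ is not regular. A regular $\omega'$ has three
properties.

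First, $T_i'\le T_i-c_3S(\rho)/2$. Indeed, the arms are joined through
$\Sigma_1$, a bridge and $\Sigma_2$ by a path with $\ell_j\le CS(\rho')$. They
are therefore also joined by a path with
$\ell_i\le CS(\rho')\le c_3S(\rho)/10$.

Second, $H'\le H+2C_3S(\rho)$. Indeed, by (g1), the first and last visits to
$\La_{3\rho}(z)$ of a path realizing $T_j'$ are connected in $\omega$ within
$\La_{K_0\rho}(z)$. So $T_j\le T_j'+2C_3S(\rho)$ by (g2).

Third, every path realizing $T_i'$ is in case (b) of Lemma~\ref{lem:surgery},
since case (a) and (g4) would contradict the first property. It thus has a
subpath $\pi\subset B$ whose ends are joined in $\La_{2\rho}(z)$, through
$\Sigma_1$, a bridge and $\Sigma_2$, by an open path with
$$\ell_j\le a_{ij}\,\ell_i(\pi)-c_1S(\rho')/2 .$$
Say that $z$ is \emph{wasteful} for a configuration if every path realizing
$T_i$ has a subpath in $\La_\rho(z)$ that admits such a replacement.

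Let a regular configuration have $N\ge1$ wasteful sites. Take a path realizing
$T_i$. Make the replacement in $cN$ disjoint boxes, and apply
$\cP_{ij}(a_{ij},R)$ to the remaining portions. We obtain
$T_j\le a_{ij}T_i-cNS(\rho)$. If $H\le0$, this forces
$NS(\rho)\le C\kappa T_i$.

We now use Lemma~\ref{lem:surgery}(i) and $1/T_i\le1/T_i'$. With
$t'=t+2C_3S(\rho)$, and up to additive errors $o_K(1)+o(1)$,
\begin{align*}
\P(H\le t)&\le C\sum_z\E\Big[\frac{S(\rho)}{T_i};\ H\le t,\
z\text{ usable}\Big]\\
&\le C\sum_z\E\Big[\frac{S(\rho)}{T_i};\ H\le t',\ z\text{ wasteful},\
\text{regular}\Big]\le C_4\kappa\,\P(H\le t').
\end{align*}
The constant $C_4$ does not depend on $\kappa$, $\zeta$, $K$ or the boxes.
Choose $\kappa\le1/(2C_4)$. Starting from $t=-\zeta S(R)/2$, we can iterate
this inequality at least $c\zeta K$ times. The limit in \eqref{eq:goal} is
therefore at most $2^{-c\zeta K}+o_K(1)$. Letting $K\to\infty$ completes the
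proof.
\end{proof}

\section{Rotation invariance near the critical point}

\subsection*{The effect of one edge}
In this subsection $p=1/2$. We show that opening one edge acts on distant
connections like a rotation invariant mesoscopic perturbation.

A \emph{connectivity function} of $\La_R$ is an increasing $\{0,1\}$-valued
function of the partition of $\partial\La_R$ induced by the clusters of
$\La_R$. Fixing the edges outside a smaller box $\La_{R'}$ turns it into a
connectivity function of $\La_{R'}$. The latter is constant unless two
distinct clusters cross $\La_R\setminus\La_{R'}$.

A \emph{frame} of size $r\ge10$ and centre $u$ is a set
$u+re^{i\varphi}([-2,2]^2\setminus(-1,1)^2)$. It is \emph{open} if its four
$4r\times r$ rectangles are crossed lengthwise. Let $g$ be the indicator of
this event, averaged over $\varphi\in[0,2\pi]$ and $u\in[0,1]^2$. Write
$\Delta_ef(\omega)=f(\omega\cup\{e\})-f(\omega)$, and define
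$$I_1f=\E\,\Delta_{\{0,e_1\}}f+\E\,\Delta_{\{0,e_2\}}f,\qquad
I_2f=\mathrm{Cov}(f,g).$$
For every real function $f$ of the partition of $\partial\La_R$, where
$R\ge10r$,
\begin{equation}\label{eq:I}
|I_1f|\le C\alpha(1,R)\|f\|_\infty,\qquad
|I_2f|\le C\alpha(r,R)\|f\|_\infty .
\end{equation}
Both $I_1$ and $I_2$ are nonnegative on connectivity functions.

\begin{lemma}\label{lem:ratio}
For every $\eps>0$, there is $K$ with the following property. For every
$r\ge10$, there is $\beta\in[0,C\alpha(1,r)]$ such that
$|I_1f-\beta I_2f|\le\eps\,\alpha(1,R)$ for all $R\ge Kr$ and all connectivity
functions $f$ of $\La_R$. Here $C$ does not depend on $\eps$.
\end{lemma}

\begin{proof}
\step1 Consider the gate $Q=\La_{\rho/4}$, $w=\rho/100$, $t_i=(\pm\rho/4,0)$.
Put $\rho_0=\rho/K_0$, and assume that $\rho_0\ge10r$. Let $G$ be the following
event, which does not depend on the edges of $\La_{\rho_0}$:
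\begin{itemize}
\item exactly two clusters cross $\La_w\setminus\La_{\rho_0}$;
\item they are joined in $Q\setminus\La_{\rho_0}$ to $\La_w(t_1)$ and
$\La_w(t_2)$ respectively;
\item every passage uses an edge of $\La_{\rho_0}$.
\end{itemize}
For $\sigma\in G$, let $f_\sigma$ be the connectivity function of
$\La_{\rho_0}$ which says whether the two clusters are connected in $\La_w$.
There is a bridge if $f_\sigma=1$, and there is no passage if $f_\sigma=0$. Let
$\nu_\rho$ be the law of $f_\sigma$ given $G$, and write $I(\nu_\rho)$ for the
mean of $If_\sigma$.

By (A1) and (A2), with probability at least $c\alpha(r,\rho)$ there is no
passage, although $\La_{r/2}$ is joined in $Q$ to both boxes $\La_w(t_i)$. By
Reimer's inequality, the part of this event where a third cluster crosses
$\La_w\setminus\La_{\rho_0}$ has probability at most
$CK_0^{-c}\alpha(r,\rho)$. On the rest, $G$ holds and $f_\sigma=0$, while
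adding an open frame makes $f_\sigma=1$. Fix $K_0$ large, and use the monotone
coupling of $\P$ with $\P$ conditioned on the frame being open. We get
\begin{equation}\label{eq:nu}
\P(G)\ge c,\qquad I_2(\nu_\rho)\ge c_1\alpha(r,\rho).
\end{equation}

\step2 For a linear combination $I$ of $I_1$ and $I_2$, let $e_I(R)$ be the
supremum of $-If/\alpha(r,R')$ over $R'\ge R$ and connectivity functions $f$ of
$\La_{R'}$. We claim that there are constants $K_1,C_1$ such that
\begin{equation}\label{eq:half}
e_I(\rho_0)\le e\ \text{ and }\ I(\nu_\rho)\ge C_1e\,\alpha(r,\rho)
\quad\Longrightarrow\quad e_I(K_1\rho)\le e/2 .
\end{equation}
Let $f$ be a connectivity function of $\La_{K_1\rho}$, and let $f^\omega$ be
the random function that it induces on $\La_{\rho_0}$. Then
$If=\E\,If^\omega$. Let $\mathcal A$ be the event that $f^\omega$ is not
constant, that exactly two clusters $\cC_1,\cC_2$ cross
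$\La_{K_1\rho}\setminus\La_{3\rho}$, and that $\partial\La_\rho$ is clean. Given
$\eps_1>0$, we can choose $K_1$ and the $\delta_i$ so that
$$\P(f^\omega\text{ is not constant})\le
\P(\mathcal A)+\eps_1\alpha(\rho,K_1\rho).$$
On $\mathcal A$, whatever the edges of $\La_{3\rho}$ are, $f$ is the indicator
that $\cC_1$ and $\cC_2$ are connected. Both clusters are joined to
$\La_{\rho_0}$, but they are not joined to each other outside it. So $\omega$
is operable. After the surgery, $\cC_1$ and $\cC_2$ are connected if and only
if $f_\sigma=1$, since case (a) is impossible. The surgery leaves the edges of
$\La_{\rho_0}$ independent of the others, so $f^{\omega'}=f_\sigma$ as
functions. By Lemma~\ref{lem:surgery}(i), the law of $f^\omega$ is therefore at
least $c\,\P(\mathcal A)\nu_\rho$. As $I$ vanishes on constants,
$$If\ge c\,\P(\mathcal A)I(\nu_\rho)-
\big(\P(\mathcal A)+\eps_1\alpha(\rho,K_1\rho)\big)\,e\,\alpha(r,\rho_0).$$
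For $C_1$ large, this is at least $-C\eps_1e\,\alpha(r,K_1\rho)$, where $C$ does
not depend on $\eps_1$. For a larger box, we first reveal the edges outside
$\La_{K_1\rho}$, which loses one more such constant. Taking $\eps_1$ small
proves \eqref{eq:half}.

\step3 Put $\bar I_1=I_1/\alpha(1,r)$, and let $\kappa>0$ be a small constant.
Call $I$ \emph{almost positive} if $e_I(Kr)\le\kappa\eps$, for a $K$ that will
only depend on $\eps$. Clearly $\bar I_1$ is almost positive. For
$I=I_2-\kappa\bar I_1$, we have $e_I(10r)\le C\kappa$ and
$I(\nu_\rho)\ge(c_1-C\kappa)\alpha(r,\rho)$. Repeated use of \eqref{eq:half}
shows that this $I$ is almost positive.

Suppose now that $\bar I_1-sI_2$ and $tI_2-\bar I_1$ are almost positive, and
that $t-s\ge\eps$. By \eqref{eq:nu}, for each $\rho$ one of them is at least
$c_1(t-s)\alpha(r,\rho)/2$ on $\nu_\rho$. Take a long geometric sequence of
scales $\rho$, of ratio $K_0K_1$. The same one, say $I'$, does so for at least
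half of them. For $I=I'-\kappa(t-s)I_2$, we have $e_I\le C\kappa(t-s)$ at the
start, and $I(\nu_\rho)\ge(c_1/2-C\kappa)(t-s)\alpha(r,\rho)$ at those scales.
By \eqref{eq:half}, $I$ is almost positive. We have thus shortened $[s,t]$ by a
factor $1-\kappa$.

Start from $[0,1/\kappa]$, applying \eqref{eq:half} a few more times to absorb
the factor $1/\kappa$. After a number of rounds depending only on $\eps$, we
have $t-s<\eps$. Then $|\bar I_1f-sI_2f|\le C\eps\,\alpha(r,R)$, and we take
$\beta=s\,\alpha(1,r)$.
\end{proof}

\subsection*{Crossing probabilities}
\begin{theorem}\label{th:cross}
Let $Q_j,Q_j'$, $j\le m$, be polygonal quads. Assume that every crossing of
$Q_j'$ contains a crossing of $Q_j$, and that
$(\bigcup\partial Q_j)\cap(\bigcup\partial Q_j')$ is finite. Let
$f:\{0,1\}^m\to\{0,1\}$ be increasing, and write $f(nQ)$ for its value on the
crossing indicators of the $nQ_j$. Then, for every $\theta$,
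$$\E_pf(nQ')\le\E_pf(ne^{i\theta}Q)+o(1)$$
as $n\to\infty$, uniformly over the $p$ with $L(p)\ge n$.
\end{theorem}

\begin{proof}
\step1 Put $\Pi=n^2\alpha(1,n)$. By (A2), $\Pi\to\infty$, and
$t_p=(2p-1)\Pi$ is bounded. Let $U$ be the set of points of a large disk whose
Euclidean distance to $\bigcup\partial Q_j$ exceeds $\kappa$. Define $\P^t$ by
starting from critical percolation, and opening with probability $t/\Pi$ each
edge $\{z,z+e_l\}$ with $z\in nU$. Let $\Phi(t)=\E^tf(nQ)$. Define $\Phi_\theta$
in the same way from $e^{i\theta}Q$ and $e^{i\theta}U$. By monotonicity,
$$\E^{t_p}f(nQ')\le\Phi(t_p),\qquad\Phi_\theta(t_p)\le\E_pf(ne^{i\theta}Q).$$

To pass from $\E^{t_p}f(nQ')$ to $\E_pf(nQ')$, we raise the parameter on the
$O(\kappa n^2)$ edges close to the $n\partial Q_j$. By (A1), those within
$\zeta n$ of the finitely many intersection points contribute at most
$C\zeta^c$. If $\kappa$ is small, the others are at distance at least
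$c(\zeta)n$ from the $n\partial Q_j'$. Each is pivotal with probability at most
$C(\zeta)\alpha(1,n)$, so they contribute at most $C(\zeta)\kappa$ by Russo's
formula. It is therefore enough to show that
$\Phi(t_p)-\Phi_\theta(t_p)\to0$ for fixed $\kappa$.

\step2 \emph{The Taylor coefficients of order $k$ of $\Phi$ and $\Phi_\theta$,
at any $t\in[0,t_p]$, are at most $C^k$ in absolute value.} With
$\Delta_F=\prod_{e\in F}\Delta_e$, we have
$$\Phi(t+s)=\sum_F\Big(\frac{s}{\Pi-t}\Big)^{|F|}\E^t\Delta_Ff(nQ),$$
where $F$ ranges over sets of edges based in $nU$. Consider families of
disjoint annuli that are centred at edges of $F$ and contain no edge of $F$.
We ask that their outer radii be at most $\kappa n/2$, and at least twice
their inner radii. If $\Delta_Ff\ne0$, each of these annuli is crossed by two
distinct clusters. Hence $|\E^t\Delta_Ff|\le2^{|F|}v(F)$, where $v(F)$ is the
minimum, over such families, of the product of the bounds $C\alpha$ from (A2).

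Let $x,y$ be a closest pair in $F$, at distance $D$, and take a family for
$F\setminus\{y\}$. Its annuli that meet $\La_{D/3}(y)$ have width at least
$D/3$, so there are boundedly many of them. From each of these, remove the
radii within a factor $2$ of the distance from its centre to $y$. By (A2), this
costs a constant factor. We can then add an annulus around $y$, and we get
$v(F)\le C\alpha(1,D)\,v(F\setminus\{y\})$. By induction, if $|F|=k$, there is
a spanning tree of $F$ such that
$$v(F)\le C^k\alpha(1,n)\prod_{\{x,y\}\text{ in the tree}}
\alpha(1,\|x-y\|_\infty).$$
By (A2), $\sum_{y\in\La_R}\alpha(1,\|y\|_\infty)\le CR^2\alpha(1,R)$. Cayley's
formula now gives
$$\sum_{|F|=k}v(F)\le\frac{k^{k-2}}{k!}(C\Pi)^k\le(C'\Pi)^k,$$
which proves the assertion. The same bound shows that the sets $F$ with two
edges closer than $\zeta n$ contribute at most $C_k\zeta^c$ to the coefficient.

The subsequential limits of $\Phi-\Phi_\theta$ are thus real analytic. It
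remains to show that each of its Taylor coefficients at $0$ tends to $0$.

\step3 Fix $k$, $\zeta<\kappa$ and $\eps$. Put $R=\zeta n/4$ and $r=R/K$, with
$K$ and $\beta$ given by Lemma~\ref{lem:ratio}. Let $I_l^z$ denote $I_l$
translated to $z$, and acting on the edges of $\La_R(z)$ only. Up to an error
$C_k\zeta^c$, the coefficient of $\Phi$ is
$$\frac1{k!\,\Pi^k}\sum_{z_1,\dots,z_k}
\E_{1/2}\big[I_1^{z_1}\cdots I_1^{z_k}f(nQ)\big],$$
where the $z_l\in nU$ are at mutual Euclidean distance at least $\zeta n$. The
boxes $\La_R(z_l)$ are disjoint. In each of them, $f(nQ)$ is a connectivity
function once the other edges are fixed.

Replace the $I_1^{z_l}$ by $\beta I_2^{z_l}$, one at a time. Apply
Lemma~\ref{lem:ratio} to the factor being replaced, and \eqref{eq:I} to the
others. Each term changes by at most $C_k\eps\,\alpha(1,R)^k$, and the total by
at most $C(k,\zeta)\eps$. Up to $o(1)$, the new expression is
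$(\beta n^2/\Pi)^k/k!$ times the integral of
$$\E_{1/2}\Big[f(nQ)\prod_{l\le k}
\big(\mathbf 1_{F_l}-\P_{1/2}(F_l)\big)\Big].$$
Here $F_l$ is the event that the frame of centre $nx_l$ and angle $\varphi_l$
is open. The integral is over uniform angles and $\zeta$-separated points
$x_l\in U$. The prefactor is bounded, and it is the same for $\Phi_\theta$. The
measure of integration for $\Phi_\theta$ is the rotated one. Since $r/n$ is
fixed, the integrand only involves finitely many fixed quads. By (A4) and
dominated convergence, the two integrals differ by $o(1)$. We conclude by
letting $\eps\to0$, and then $\zeta\to0$.
\end{proof}

\subsection*{Travel times}
Given $\theta$, $\eps$ and $n$, say that $\gamma'$ is a \emph{rotated copy} of
$\gamma$ if it lies within $\eps n$ of $e^{i\theta}\gamma$, and if its ends lie
within $\eps n$ of the corresponding ends of $e^{i\theta}\gamma$.

\begin{lemma}\label{lem:copy}
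Fix $\theta$, $M$, $\eps$ and $0<\lambda<\lambda'$. For large $n\le L$, two
configurations $\omega,\omega'$ of parameter $p$ can be coupled as follows.
With probability at least $1-\eps$, every $\omega$-open $\gamma\subset\La_{Mn}$
has an $\omega'$-open rotated copy $\gamma'$ with
$m_{\lambda'n}(\gamma')\le m_{\lambda n}(\gamma)$.
\end{lemma}

\begin{proof}
We divide all lengths by $n$, and compare curves in the uniform distance up to
reparametrization. Paths whose ends are closer than $\eps/2$ can be copied by a
single vertex, so we ignore them. For each $s$, the maximum of $m_s$ over open
paths in $\La_M$ is tight, by the bound on $J$. By \cite[Section 2]{AB}, with
probability at least $1-\eps/4$ all our paths therefore belong to a fixed
compact set $\mathcal K$ of curves with distinct ends.

For a power of two $s<1$, the six-arm bound gives $\delta(s)<s/10$ with the
following property. For large $n$, with probability at least $1-\eps s/10$, any
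two vertices of $\La_{2M+2}$ that are within $3\delta(s)$ of each other, and
that each have two disjoint open arms to distance $3s$, are connected within
distance $2s$. Chaining such connections, we obtain on this event:
\begin{itemize}
\item[$(*)$] if an open path passes within $\delta(s)$ of every point of a
curve $\xi$, and its ends are farther than $4s$ from $\xi$, then some open walk
is at uniform distance at most $3s$ from $\xi$.
\end{itemize}

Let $\gamma_0\in\mathcal K$, and put $\lambda''=(\lambda+\lambda')/2$. Divide
$\gamma_0$ into $m_{\lambda''}(\gamma_0)$ pieces of Euclidean diameter at most
$\lambda''$. Follow a simple arc in the first piece until it first meets a
later piece, and continue in the last piece containing that point. In this way
we find a simple arc $\xi\subset\gamma_0$, with the same ends, such that
$m_{\lambda''}(\xi)\le m_{\lambda''}(\gamma_0)$. By the Schoenflies theorem,
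$\xi=\phi([0,1]\times\{0\})$ for a homeomorphism $\phi$ of the plane. Put
$\xi_u=\phi([u,1-u]\times\{0\})$. Choose $u$ such that the ends of $\xi_{5u}$
are within $\eps/4$ of those of $\xi$.

Let $Q$ and $Q'$ be polygonal quads that closely approximate
$$\phi([4u,1-4u]\times[-v,v])\quad\text{and}\quad
\phi([2u,1-2u]\times[-v/2,v/2]).$$
Every lengthwise crossing of $Q'$ contains one of $Q$. Choose $s'$ small, and
then $v$ small. Then $(*)$, with $s'$, applies to $e^{i\theta}\xi_{5u}$ and to
any crossing of $e^{i\theta}Q$. After loop erasure, it yields an open path
$\gamma'$ close to $e^{i\theta}\xi_{5u}$, with nearly the same ends, and with
$m_{\lambda'}(\gamma')\le m_{\lambda''}(\gamma_0)$.

Next, choose $s$ so small that the ends of $\xi$ are farther than $5s$ from
$\xi_u$, and that every curve within $3s$ of $\xi_u$ crosses $Q'$. Let $\gamma$
be an open path close enough to $\gamma_0$. Then
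$m_{\lambda''}(\gamma_0)\le m_\lambda(\gamma)$, and $(*)$ applied to $\xi_u$
shows that $Q'$ is crossed.

Finitely many such neighbourhoods cover $\mathcal K$. This gives finitely many
pairs $(Q_j,Q_j')$, which we may take in general position. By
Theorem~\ref{th:cross} and Strassen's theorem, there is a coupling in which,
with probability $1-o(1)$, the quad $e^{i\theta}Q_j$ is crossed in $\omega'$
whenever $Q_j'$ is crossed in $\omega$. This coupling has the required
property.
\end{proof}

\begin{theorem}[rotation invariance]\label{th:rot}
Fix $\theta$, $M$ and $\eps$. For large $n\le L$, two copies $(\omega,\eta)$ and
$(\omega',\eta')$ of the model can be coupled as follows. With probability at
least $1-\eps$, every $\omega$-open $\gamma\subset\La_{Mn}$ has an
$\omega'$-open rotated copy whose passage time for $\eta'$ is at most
$(1+\eps)\ell(\gamma)+\eps S(n)$.
\end{theorem}

\begin{proof}
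Take $\eps'\ll\eps$, then $N$ and $K$ large, and put $r_k=(1+k/N)n/K$ for
$0\le k\le N$. Let $a_k$ be given by Theorem~\ref{th:compare} for $r_k$,
$\eps'$ and $2M+2$. The numbers $a_kS(r_k)$ are within a bounded factor of each
other. So $a_{k+1}S(r_{k+1})\le(1+\eps')a_kS(r_k)$ for some $k$. Now apply
successively the first inequality of Theorem~\ref{th:compare} in
$(\omega,\eta)$ with $r_k$, Lemma~\ref{lem:copy} with $\lambda n=r_k$ and
$\lambda'n=r_{k+1}$, and the second inequality of Theorem~\ref{th:compare} in
$(\omega',\eta')$ with $r_{k+1}$.
\end{proof}

\section{Convergence of the asymptotic shape}

In this section $p>1/2$, and we write $S=S(L)$.

\begin{theorem}[roundness]\label{th:main}
Assume $(H)$. Then, uniformly on the Euclidean unit circle,
$$\lim_{p\downarrow1/2}\frac{\mu_p(x)}{\mu_p(e_1)}=1 .$$
Equivalently, $\mu_p(e_1)A_p$ converges to the Euclidean unit disk in the
Hausdorff distance.
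\end{theorem}

\begin{coro}[Benjamini's conjecture]
The asymptotic shape for the chemical distance in bond percolation on $\Z^2$,
rescaled to have radius $1$ along the axes, converges to the Euclidean unit
disk as $p\downarrow1/2$.
\end{coro}

Theorem~\ref{th:rot} only concerns boxes of size $O(L)$. We first show that
such boxes determine $\mu_p$, uniformly in $p$. The auxiliary distance with
jumps follows an idea of \cite{GM2}.

\begin{lemma}\label{lem:finite}
For $p$ close to $1/2$,
\begin{equation}\label{eq:order}
c\,\frac SL\,\|x\|_2\le\mu_p(x)\le C\,\frac SL\,\|x\|_2 .
\end{equation}
Moreover, given $\eps>0$, let $M$ be large enough and let $L\ge M$. With
probability at least $1-\eps$, every open path $\gamma\subset\La_{4ML}$, from
$u$ to $v$, satisfies $\ell(\gamma)\ge\mu_p(v-u)-\eps MS$.
\end{lemma}

\begin{proof}
\step1 Put $T(u,v)=d(u^*,v^*)$. Let $k\ge10$ be the least integer such that
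$\La_{2kL}(x)\setminus\La_{kL}(x)$ contains an open circuit around $x$, and the
infinite cluster meets $\La_{kL/2}(x)$. By (A1), $k$ has an exponential tail.
For $u,v\in\La_L(x)$, we have $T(u,v)\le bX_{2kL}(x)$. By
Lemma~\ref{lem:moments}, the variable
$$Y(x)=\max_{u,v\in\La_L(x)}T(u,v)/S$$
has bounded moments of all orders. Hence
$\|T(u,v)\|_2\le CS(1+\|u-v\|_\infty/L)$. With \eqref{eq:mu}, this gives the
upper bound in \eqref{eq:order}. The lower bound follows from \eqref{eq:lower},
applied at scale $L$ to a long optimal path.

\step2 Let $\tilde T(u,v)$ be the least cost of a route from $u$ to $v$ in
$\La_{4ML}$. The route may use open edges at cost $\eta_e$, and jumps of size at
most $L$ at cost $M^{1/10}S$. Then $\tilde T\le CM^{11/10}S$, so an optimal
route makes $O(M)$ jumps.

For $y\in[0,L)^2\cap\Z^2$, consider the grid of mesh $L$ through $y$. Define
$\tilde T_y$ like $\tilde T$, after raising to $b$ the passage times of the
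edges within the range of dependence of this grid. The cells of the grid are
then independent. Resampling a cell can only increase $\tilde T_y$ if the
optimal route uses an edge of that cell, and then by at most $M^{1/10}S$. By
\eqref{eq:lower}, the route uses at most $CM^{11/10}+CMW$ cells. The
Efron--Stein inequality gives $\mathrm{Var}\,\tilde T_y\le CM^{13/10}S^2$. The
average of $\tilde T_y$ over $y$ lies between $\tilde T$ and $(1+C/L)\tilde T$.
As $L\ge M$, we obtain
\begin{equation}\label{eq:var}
\mathrm{Var}\,\tilde T(u,v)\le CM^{13/10}S^2 .
\end{equation}

\step3 With probability tending to $1$ as $M\to\infty$, we have $Y\le M^{1/50}$
throughout $\La_{4ML}$, and the finite clusters meeting this box have diameter
at most $M^{1/50}L$. On this event, the ends of a jump, or of a path in a finite
cluster, are at $T$-distance at most $M^{1/10}S/3$. Therefore
$T\le\tilde T+M^{1/10}S$. By Step 1 and \eqref{eq:mu},
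$$\E\tilde T(u,v)\ge\mu_p(v-u)-o(M)S .$$
Take a net of mesh $M^{0.85}L$ in the box; it has $O(M^{0.6})$ pairs of points.
By \eqref{eq:var} and Chebyshev's inequality, with probability
$1-O(\eps^{-2}M^{-0.1})$ we have $\tilde T(u,v)\ge\mu_p(v-u)-\eps MS/2$ for all
these pairs. Moving $u$ and $v$ to the net changes each side by
$O(M^{0.95}S)$. The lemma follows, since $\ell(\gamma)\ge\tilde T(u,v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix $\theta$ and a small $\eps>0$, and take $M$ large as in
Lemma~\ref{lem:finite}. Call $z\in\Z^2$ \emph{slow} if every open path in
$\La_{ML}(MLz)$, from $u$ to $v$, satisfies
$$(1+\eps)\,\ell\ge\mu_p\big(e^{i\theta}(v-u)\big)-2\eps MS .$$
Use Theorem~\ref{th:rot} with $n=L$, and apply Lemma~\ref{lem:finite} to the
rotated copies. We find that $z$ is slow with probability at least $1-2\eps$,
once $p$ is close enough to $1/2$.

Fix such a $p$, and $x\in\Z^2\setminus\{0\}$. Let $\gamma$ be an optimal path
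from $0^*$ to $(kx)^*$. With probability tending to $1$ as $k\to\infty$, it
stays in a box of radius $O(k)$, and the variables $W$ below are $o(k)$. Cut
$\gamma$ at scale $ML$, with one change. A piece that starts at a site $z$ which
is not slow runs until the \emph{last} visit of $\gamma$ to $\La_{ML}(MLz)$.
Each such site is then used at most once.

Consider a piece from $u$ to $v$. If it is not the last piece and it starts at a
slow site, then $\|v-u\|_\infty\ge ML/2$. By \eqref{eq:order},
$\mu_p(e^{i\theta}(v-u))$ is then at most $1+C\eps$ times its passage time. For
any other piece, $\mu_p(e^{i\theta}(v-u))\le CMS$. By Lemma~\ref{lem:animal},
there are at most $C\eps^{1/4}|\Gamma_{ML}(\gamma)|+W$ of these other pieces.
By \eqref{eq:lower},
$$M|\Gamma_{ML}(\gamma)|\le C|\Gamma_L(\gamma)|+CM\le C\ell(\gamma)/S+o(k).$$
Summing over the pieces, dividing by $k$ and letting $k\to\infty$, we obtain
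$$\mu_p(e^{i\theta}x)\le(1+C\eps^{1/4})\,\mu_p(x).$$
This extends to all $x\in\R^2$ by homogeneity and continuity. Using $\theta$ and
$-\theta$, we get $\mu_p(e^{i\theta}e_1)/\mu_p(e_1)\to1$ as $p\downarrow1/2$. By
\eqref{eq:order}, the norms $\mu_p/\mu_p(e_1)$ are equicontinuous, so the
convergence is uniform in $\theta$.
\end{proof}

\noindent\textbf{Remarks.}
\begin{itemize}
\item Assumption $(H)$ allows horizontal edges to cost $1$ and vertical edges
to cost $100$. At $p=1$ the shape is then a very flat rhombus, and it still
becomes a disk as $p\downarrow1/2$.
\item By \eqref{eq:order}, Lemma~\ref{lem:moments} and Theorem~\ref{th:lower},
$L(p)\mu_p(e_1)$ is of the order of the typical chemical distance, at parameter
$p$, across a box of size $L(p)$.
\item The proof gives no rate of convergence. It also uses the finite range of
dependence in an essential way, and we make no claim for the general ergodic
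passage times allowed in \cite{GM}.
\end{itemize}

\end{document}
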